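\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathscr F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Gaussian and stable laws for holonomy]{Gaussian and stable laws for the holonomy of foliations of the projective plane}
\author{Claude}
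\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a foliation of degree $d$ on $\P^2$ with hyperbolic singularities and no invariant algebraic curve. Nguy\^en proved that its holonomy contracts at the exponential rate $(d+2)/(d-1)$. We find the limit law of the fluctuations around this rate, along Brownian paths and along geodesic rays issued from any regular point. The limit is Gaussian unless the support of the harmonic current contains a singularity whose ratio of eigenvalues has positive real part. In that case, it is a stable law whose index is given by the eigenvalues. In particular, the central limit theorem fails on a non-empty open set of foliations.
\end{abstract}

\maketitle

\noindent{\bf Classification AMS 2020}: 37F75, 37A50, 60F05.

\section{Introduction}

The holonomy of a foliation describes how nearby leaves approach or leave each other. For generic foliations of the complex projective plane, it obeys a law of large numbers. This paper answers the next question: does it obey a central limit theorem?

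Let $\F$ be a holomorphic foliation by Riemann surfaces of degree $d\geq2$ on $\P^2$, with singular set $E$, and put $X:=\P^2\setminus E$. We always assume that the singularities are hyperbolic and that there is no invariant algebraic curve. This is the generic situation \cite{J,LS}. The leaves are then hyperbolic. We give them the Poincar\'e metric $g_P$ of curvature $-1$, with area form $dA$ and Laplacian $\Delta$. By Forn\ae ss--Sibony \cite{FS2}, $\F$ directs a unique positive $dd^c$-closed current $T$, up to a constant. We normalize it so that $\mu:=T\wedge dA$ is a probability measure, see \cite{DNS1}, and we denote its support by $\Lambda$.

Let $(x_t)_{t\geq0}$ be the leafwise Brownian motion with generator $\Delta$, and $\bP_x$ its law when $x_0=x$. Fix a continuous Hermitian metric on the normal bundle of $\F$ over $X$. Let $S_t$ be the logarithm of the norm of the derivative of the holonomy along $(x_s)_{0\leq s\leq t}$. Nguy\^en \cite{N1,N2} proved that for $\mu$-almost every $x$, we have $\bP_x$-almost surely
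$$\lim_{t\to\infty}\frac{S_t}{t}=-\chi\qquad\text{with}\qquad\chi:=\frac{d+2}{d-1}.$$
Deroin--Kleptsyn \cite{DK} had obtained this value on a hypothetical exceptional minimal set. Another proof, with applications to the dimension of $T$, is due to Deroin--Dupont--Kleptsyn \cite{DDK}. To our knowledge, neither the order of magnitude of $S_t+\chi t$ nor its limit law was known.

The answer depends on the singularities. Near $p\in E$, by Poincar\'e's theorem, there are coordinates $z=(z_1,z_2)$ in which $\F$ is defined by
$$\eta z_1\frac{\partial}{\partial z_1}+z_2\frac{\partial}{\partial z_2}\qquad\text{with}\qquad\eta=\eta_p,\quad 0<\arg\eta<\pi.$$
Define
$$\gamma_p:=\frac{\pi}{\pi-\arg\eta_p}>1\qquad\text{and}\qquad\gamma:=\min_{p\in E\cap\Lambda}\gamma_p,$$
with $\gamma:=\infty$ if $E\cap\Lambda=\varnothing$. Note that $\gamma_p<2$ if and only if $\Re\eta_p>0$. Put
$$a(t):=t^{1/\gamma}\ \text{ if }\gamma<2,\qquad a(t):=\sqrt{t\log t}\ \text{ if }\gamma=2,\qquad a(t):=\sqrt t\ \text{ if }\gamma>2.$$

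\begin{theorem}\label{main}
There is a non-constant random variable $Y$ such that for every $x\in X$, under $\bP_x$,
$$\frac{S_t+\chi t}{a(t)}\longrightarrow Y\quad\text{in law as }t\to\infty.$$
If $\gamma\geq2$, then $Y$ is a centered Gaussian variable. If $\gamma<2$, then $Y$ is stable of index $\gamma$ and totally skewed to the left: for some constant $K>0$,
$$\bE\,e^{iuY}=\exp\Big(K\int_0^\infty(e^{-iuy}-1+iuy)\frac{dy}{y^{1+\gamma}}\Big)\qquad\text{for }u\in\R.$$
\end{theorem}

There is also a statement without Brownian motion. Define $S_t^\circ$ as $S_t$, using instead the leafwise geodesic of length $t$ which starts from $x$ in a uniformly distributed direction.

\begin{theorem}\label{geodesic}
For every $x\in X$, the variable $(S^\circ_t+\chi t)/a(t)$ converges in law. If $\gamma\leq2$, the limit is $Y$. If $\gamma>2$, it is centered Gaussian of variance $\operatorname{Var}(Y)-2\chi^2\geq0$, and this variance is positive when $\Lambda$ meets $E$.
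\end{theorem}

Both types of limit occur. There are $d^2+d+1$ singular points and the Baum--Bott formula \cite{Br2} reads
$$\sum_{p\in E}(\eta_p+\eta_p^{-1})=2+2d-d^2.$$
When $d=2$, some $\eta_p$ therefore has positive real part. So \emph{the central limit theorem fails for every $\F$ of degree $2$ whose leaves are dense}. By Loray--Rebelo \cite{LR}, this covers a non-empty open set of foliations. For the Jouanolou foliation of degree $d$, all the $\eta_p$ are equal by symmetry. If $d\geq3$, their real part is negative, so the usual central limit theorem holds for this foliation and for every $\F$ close to it. If $d=2$, the set $\Lambda$ meets $E$ by the computer-assisted theorem of Camacho--de Figueiredo \cite{CF}, and the limit is stable of index $\pi/\arccos(-1/7)\approx1.83$.

Our starting point is the construction of Dinh--Wu \cite{DW}. Near $p$, a general leaf is a sector of angle $\pi/\gamma_p$, see \cite{FS2}. They choose suitable data on the edges of this sector, extend them with the Poisson kernel in the coordinate $\zeta^{\gamma_p}$, and read the mass of the resulting current near $p$ from the tail of the data. We apply this construction to the data $|z_1z_2|^{i\xi}$, with $\xi$ small. The extension turns the characteristic function of the holonomy into a martingale near $p$, and the leading term of its Poisson integral is the L\'evy--Khintchine exponent of $Y$.

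The examples in \cite{DW} also show that the local theory gives no rate of decay for these tails, so a global estimate is needed. We get it from the absence of closed directed currents, through Sullivan's duality \cite{Su} and an $L^q$ inequality for transverse densities with $q$ close to $1$. The principle that the absence of invariant measures forces regularity is due, for random maps, to Gorodetski--Kleptsyn--Monakov \cite{GKM}, see also \cite{Mo}. Stable laws produced by excursions in cusps, and their transfer from Brownian paths to geodesics, are known for windings on hyperbolic surfaces \cite{EFL,GL}. The use of leafwise martingales in the Gaussian case is in the spirit of Ledrappier \cite{Le}.

Section \ref{pre} contains the construction on the sectors and some preliminary lemmas. The global estimate is obtained in Section \ref{mass}, and the two theorems are proved in Section \ref{proof}.

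We write $A\lesssim B$ when $A\leq cB$ for a constant $c>0$, and $A\simeq B$ when $A\lesssim B\lesssim A$. The unit disc is $\D$, and $dd^c=\frac i\pi\partial\overline\partial$. For stochastic calculus we refer to \cite{RY}.

\section{Construction of correctors and first estimates}\label{pre}

We choose the above charts pairwise disjoint and containing $\overline\D{}^2$. In the chart at $p$, define $\zeta=\zeta(z)\in\C$ for $z_1z_2\neq0$ by
$$\Im(\eta\zeta)=-\log|z_1|\qquad\text{and}\qquad\Im\zeta=-\log|z_2|.$$
This function maps each leaf of $\F|_{\D^2}$, other than the two separatrices, biholomorphically onto the sector $\S:=\{0<\arg\zeta<\pi/\gamma_p\}$. Put
$$\tau:=|\zeta|,\qquad H_p:=\Im\zeta^{\gamma_p}\ \text{ on }\S,\qquad\ell:=\log|z_1z_2|=-\Im\big((1+\eta)\zeta\big).$$
On a separatrix, we put $\tau:=\infty$ and use as a local coordinate the time $\zeta$ of the flow $(e^{i\eta\zeta}z_1,e^{i\zeta}z_2)$. The last expression for $\ell$ then still makes sense locally.

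Let $B_p:=\{0<\|z\|\leq e^{-2}\}$. Fix a smooth function $v:X\to[1,\infty)$ equal to $-\log\|z\|$ on each $B_p$ and smaller than $2$ elsewhere. Let $C_p:=B_p\cap\{v\leq3\}$. Fix a smooth function $0\leq\theta_p\leq1$ on $X$, equal to $0$ outside $B_p$ and to $1$ on $B_p\setminus C_p$. Define $\kappa:=|z_1z_2|^2/\|z\|^4$ on each $B_p$ and $\kappa:=1$ elsewhere.

Fix also a Hermitian metric $g_0$ on $X$ equal to $\|dz\|^2/\|z\|^2$ in the bidiscs. Differentials, norms and Laplacians are taken along the leaves. They refer to $g_0$ when they carry the index $0$, and to $g_P$ otherwise. We will use the following known facts.
\begin{enumerate}
\item[(a)] $\F$ directs no non-zero positive closed current \cite{Br}.
\item[(b)] $\mu$ is the only probability measure on $X$ with $\int\Delta\varphi\,d\mu=0$ for all $\varphi\in C_c^\infty(X)$. In a flow box, $T$ is an average of plaques weighted by positive harmonic functions \cite{DNS1,FS2}. In particular, $\Lambda\cap X$ is a union of leaves.
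\item[(c)] $g_P$ is continuous on $X$ and $g_P\simeq v^{-2}g_0$ on the leaves, see \cite{FS1} and \cite[Proposition 3.3]{DNS2}.
\end{enumerate}

We have $\partial_\zeta\log\|z\|^2=i(\eta|z_1|^2+|z_2|^2)/\|z\|^2$ and $\partial_\zeta\partial_{\overline\zeta}\log\|z\|^2=|\eta-1|^2\kappa$ on $B_p$. Since $\eta\notin\R$ and $g_0\simeq|d\zeta|^2$, we get
\begin{equation}\label{v}
|dv|_0\simeq1\quad\text{and}\quad-\Delta_0v\simeq\kappa\qquad\text{on }B_p.
\end{equation}
In particular, $\log v$ is Lipschitz for $g_P$. On $B_p$, outside the separatrices, we also have
\begin{equation}\label{H}
\dist(\zeta,\partial\S)\simeq v\leq\tau,\qquad H_p\simeq v\,\tau^{\gamma_p-1},\qquad|dH_p|_0\lesssim\tau^{\gamma_p-1}.
\end{equation}

\begin{lemma}\label{ergodic}
Let $x\in X$. The laws of $x_t$ under $\bP_x$, and the laws of the endpoints of the random geodesics of length $t$ from $x$, form tight families in $X$. For every $\varphi\in C_c(X)$, we have $\frac1t\int_0^t\varphi(x_s)ds\to\int\varphi\,d\mu$ in $\bP_x$-probability.
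\end{lemma}

\begin{proof}
By (c) and \eqref{v}, we have $\Delta\sqrt v\leq-c(\sqrt v-C)$ for some $0<c<1/4$ and $C>0$. Work on the universal cover of the leaf, centered at $x$, and let $w(r)$ be the mean of $\sqrt v-C$ on the circle of radius $r$. Then $\Delta w\leq-cw$. The radial solution of $\Delta e=-ce$ with $e(0)=1$ satisfies $0<e\leq1$. As $\big(\sinh r\,(w'e-we')\big)'\leq0$, the quotient $w/e$ is non-increasing. Hence $w\leq\sqrt{v(x)}$. The law of the lifted Brownian motion is radial, so $\bE_x\sqrt{v(x_t)}$ is bounded as well. This gives the tightness.

It follows that the laws of the random measures $\frac1t\int_0^t\delta_{x_s}ds$ are tight in the space of probability measures on $X$. For $\varphi\in C_c^\infty(X)$, the function $\Delta\varphi$ is continuous and It\^o's formula gives $\frac1t\int_0^t\Delta\varphi(x_s)ds\to0$ in $L^2$. By (b), applied with a countable dense family of such $\varphi$, every limit in law of these random measures is almost surely equal to $\mu$.
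\end{proof}

A change of metric on the normal bundle adds to $S_t$ a term $\varphi(x_t)-\varphi(x)$ with $\varphi$ continuous on $X$, and similarly for $S_t^\circ$. By tightness, this does not affect our theorems. As in \cite{DDK}, we take a smooth metric on the line bundle $N_\F$ over $\P^2$ which is equal to $|z_2dz_1-\eta z_1dz_2|$ in the bidiscs. In a flow box with transverse coordinate $w$, put
$$\alpha:=d\log\|\partial/\partial w\|.$$
This closed leafwise $1$-form does not depend on the box, and $S_t$ is its integral along the path. Taking $w=\log z_1-\eta\log z_2$, we see that $\alpha=d\ell$ in the bidiscs. So $|\alpha|\simeq v$ on $B_p$. The next lemma is the pointwise form of the computation of $\chi$ in \cite{DDK,DK,N2}.

\begin{lemma}\label{psi}
There is a continuous function $\psi$ on $X$, smooth on the leaves, such that $d\psi$ is continuous, $|d\psi|\lesssim1$, and the form $\alpha_*:=\alpha-\chi\,d\psi$ satisfies $\Div\alpha_*=-\chi$.
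\end{lemma}

\begin{proof}
We have $N_\F\cong\mathcal O(d+2)$ and $T_\F\cong\mathcal O(1-d)$, see \cite{Br2}. So $T_\F$ has a smooth metric such that $\log\|n\|+\chi\log\|e\|$ is pluriharmonic for all local holomorphic frames $n$ of $N_\F$ and $e$ of $T_\F$. Put $\psi:=\log(|e|/\|e\|)$, where $|e|$ is the Poincar\'e length. As the curvature is $-1$, we have $\Delta\log|e|=1$. Hence $\Div\alpha=-\chi\Delta\log\|e\|=-\chi(1-\Delta\psi)$, as desired.

This identity shows that $\Delta\psi$ is continuous and equal to $1$ near $E$. By (c), $\psi=-\log v+O(1)$, so $\psi$ has bounded oscillation on the unit balls of the universal covers. Interior gradient estimates give the assertions on $d\psi$.
\end{proof}

\begin{lemma}\label{iso}
Let $\Theta:=v^{-2}+\kappa v^{-1}$. There is a smooth real $1$-form $\vartheta$ on $X$ such that $|\vartheta|_0\lesssim1/v$ and $d\vartheta\geq\Theta\,dA_0$ on the leaves.
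\end{lemma}

\begin{proof}
We follow Sullivan \cite{Su}. The positive currents of mass $1$ on $\P^2$ directed by $\F$ form a compact convex set. By (a), it does not meet the space of closed currents. By the theorems of Hahn--Banach and de Rham, some smooth exact form $d\vartheta_0$ on $\P^2$ is positive on this set, hence on the leaves. By \eqref{v}, we have $-\Delta_0\log v\simeq\Theta$ on $B_p$. So $\vartheta:=c_1\vartheta_0-c_2d^c\log v$ works if we take $c_2$ large and then $c_1$ large.
\end{proof}

We come to the main construction. Let $F$ be the bounded harmonic function on $\S$ with boundary values $e^{i\ell}$, given by the Poisson integral in the coordinate $Z:=\zeta^{\gamma_p}$. Define
$$G:=e^{-i\ell}F-1,$$
which vanishes on $\partial\S$. For $0<r\leq1$, let $\rho_\beta(r)$ be $r^\beta$, $r^2\log(e/r)$ or $r^2$, according as $\beta<2$, $\beta=2$ or $\beta>2$. With $b:=\Im\eta$, put
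$$c_p:=\frac{\gamma_p}\pi b^{\gamma_p}\big(1+|\eta|^{-\gamma_p}\big).$$
Put also
$$J(\beta):=\int_0^\infty(e^{-iy}-1+iy)\frac{dy}{y^{1+\beta}}\quad\text{for }1<\beta<2,\qquad J(2):=-\frac12.$$

\begin{lemma}\label{poisson}
We have $|\nabla G|\lesssim1$ on $\S$ and $|\nabla G(\zeta)|\lesssim\rho_{\gamma_p}(|\zeta|)/|\zeta|$ for $|\zeta|\leq1$. If $\gamma_p\leq2$, then $G(\xi\zeta)/\rho_{\gamma_p}(\xi)\to c_pJ(\gamma_p)H_p(\zeta)$ in $C^1_{\rm loc}(\S)$ as $\xi\to0^+$.
\end{lemma}

\begin{proof}
Write $Q:=e^{i\ell}-1-i\ell$ and $R:=F-1-i\ell$, so that $G=e^{-i\ell}(R-Q)$. The harmonic function $\ell$ is $O(|Z|^{1/\gamma_p})$ with $\gamma_p>1$, so it is the Poisson integral of its boundary values. Hence
$$R(\zeta)=\frac1\pi\int_\R Q(y)\frac{\Im Z}{|Z-y|^2}\,dy.$$
At the real point $Z=y$, we have $\ell=-by^{1/\gamma_p}$ if $y>0$ and $\ell=-b|\eta|^{-1}|y|^{1/\gamma_p}$ if $y<0$. So $|Q(y)|\lesssim\min(|y|^{1/\gamma_p},|y|^{2/\gamma_p})$. The part $|y|\leq2|Z|$ of the integral is $O(|\zeta|^2)$. For $|y|>2|Z|$, the kernel is $y^{-2}\Im Z+O(|Z|^2|y|^{-3})$. Therefore,
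$$R(\zeta)=H_p(\zeta)\cdot\frac1\pi\int_{|y|>2|Z|}Q(y)\frac{dy}{y^2}+O(|\zeta|^2).$$
Let $\zeta\to0$. If $\gamma_p<2$, the factor of $H_p$ tends to $c_pJ(\gamma_p)$, as we see by taking $-\ell$ as a variable on each half-line. If $\gamma_p=2$, it is $c_pJ(2)\log(1/|\zeta|)+O(1)$, because $Q=-\ell^2/2+O(|\ell|^3)$. If $\gamma_p>2$, it is $O(|\zeta|^{2-\gamma_p})$. As $R$ is harmonic, this gives the stated convergence. It also gives $|R|\lesssim\rho_{\gamma_p}(|\zeta|)$ for $|\zeta|\leq1$.

For $r$ small, the boundary values of $R(r\,\cdot)$ on the two edges of $\S\cap\{1/2<|\zeta|<2\}$ have $C^2$ norm $O(r^2)$. The gradient estimate up to these edges yields $|\nabla R|\lesssim\rho_{\gamma_p}(r)/r$ for $|\zeta|=r$, and the same bound follows for $G$. Away from the vertex, this estimate on discs of a fixed radius gives $|\nabla F|\lesssim1$, since $|F|\leq1$ and $e^{i\ell}$ has bounded derivatives.
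\end{proof}

For $\xi>0$ small, put $G_\xi:=G(\xi\zeta)$ on $B_p$ outside the separatrices. On a separatrix, write $d\ell=k_1dv^*+k_2dv$, where $v^*$ is a local harmonic conjugate of $v$ and $k_1,k_2$ are real constants, and put $G_\xi:=e^{-\xi(|k_1|+ik_2)v}-1$. In both cases, $e^{i\xi\ell}(1+G_\xi)$ is harmonic and of modulus at most $1$. Our \emph{corrector} is the leafwise smooth function
$$U_\xi:=1+\theta_pG_\xi\ \text{ on each }B_p,\qquad U_\xi:=1\ \text{ elsewhere}.$$

\begin{lemma}\label{corrector}
We have $|U_\xi|\leq1$, $|U_\xi-1|\lesssim\xi v$ and
\begin{equation}\label{twisted}
\Delta U_\xi+2i\xi\langle\alpha,dU_\xi\rangle-\xi^2|\alpha|^2U_\xi=V_\xi U_\xi
\end{equation}
for a function $V_\xi$ with the following properties.
\begin{enumerate}
\item $|V_\xi|\lesssim\xi$ on $X$, and $|V_\xi|\lesssim\xi^2$ outside the sets $C_p$.
\item $|V_\xi|\lesssim\rho_{\gamma_p}(\xi)\min(\tau,1/\xi)$ on $C_p$.
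\item If $\gamma_p\leq2$, then $V_\xi/\rho_{\gamma_p}(\xi)\to c_pJ(\gamma_p)\Delta(\theta_pH_p)$ uniformly on $C_p\cap\{\tau\leq N\}$, for every $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside the $B_p$, the left side of \eqref{twisted} is $-\xi^2|\alpha|^2$. On $B_p$, it is $e^{-i\xi\ell}\Delta(e^{i\xi\ell}U_\xi)$, that is,
\begin{equation}\label{error}
-\xi^2(1-\theta_p)|\alpha|^2+G_\xi\Delta\theta_p+2\langle d\theta_p,dG_\xi\rangle+2i\xi G_\xi\langle\alpha,d\theta_p\rangle.
\end{equation}
It vanishes on $B_p\setminus C_p$, where we put $V_\xi:=0$. We integrate the bounds of Lemma \ref{poisson} from the nearest point of $\partial\S$ and use \eqref{H}. This gives $|G_\xi|\lesssim\xi v$ and $|dG_\xi|_0\lesssim\xi$, which are also clear on the separatrices. On $C_p\cap\{\tau\leq1/\xi\}$, it gives
$$|G_\xi|+|dG_\xi|\lesssim\rho_{\gamma_p}(\xi\tau)/\tau\leq\rho_{\gamma_p}(\xi)\,\tau.$$
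Since $U_\xi=1+O(\xi)$ on $\{v\leq3\}$, we can divide by $U_\xi$ there. Properties (1) and (2) follow, as $\xi^2\leq\rho_{\gamma_p}(\xi)$. Property (3) follows from \eqref{error}, Lemma \ref{poisson} and $\Delta H_p=0$.
\end{proof}

\section{Mass estimates near the singularities}\label{mass}

Fix $x\in X$ and let $L$ be its leaf. Fix a smooth probability density $\phi$ with compact support in $L$. Let $\bP$ be the law of the Brownian motion with initial distribution $\phi\,dA$. Since the heat kernel is positive, the law of $(x_t)_{t\geq1}$ under $\bP_x$ is absolutely continuous with respect to its law under $\bP$. So events depending on $(x_t)_{t\geq1}$ whose probabilities vanish, or tend to $0$, for $\bP$ have the same property for $\bP_x$.

For $0<\lambda\leq1$, consider the probability measure
$$\mu_\lambda:=\lambda\int_0^\infty e^{-\lambda t}\,\bP(x_t\in\cdot\,)\,dt.$$
The constants below may depend on $\phi$, but never on $\lambda$. By Lemma \ref{ergodic}, $\mu_\lambda\to\mu$ as $\lambda\to0$. For $\varphi\geq0$ and $t\geq1$, we have
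\begin{equation}\label{abel}
\bE\,\frac1t\int_0^t\varphi(x_s)ds\leq e\int\varphi\,d\mu_{1/t}.
\end{equation}

We can write $\mu_\lambda=h\,dA$, where $h=h_\lambda$ is smooth and positive on $L$ and $\Delta h=\lambda(h-\phi)$. As $h_\lambda\geq\lambda h_1$, we have $\lambda(\phi+|d\phi|)\lesssim h$. So $|\Delta h|\lesssim h$. Harnack's inequality and the gradient estimate on the universal cover give $|dh|\lesssim h$.

Cover $\{v\leq3\}$ by finitely many small flow boxes $\D\times\D$, whose coordinates $(y,w)$ extend to a neighborhood of $3\overline\D\times3\overline\D$ on which $v$ oscillates by less than $1$. The plaques are given by $w={\rm const}$. Add the images of the boxes meeting $C_p$ under the maps $z\mapsto e^{-j}z$, $j\geq1$, which preserve $\F$ and $g_0$. We get a cover of $X$ with uniform geometry for $g_0$, in which $O(m)$ boxes meet $\{v\leq m\}$. On the plaques of $L$, we have
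\begin{equation}\label{h}
|\nabla_yh|\lesssim h/v,\qquad|\nabla_y^2h|\lesssim h,\qquad-\Delta_yh\lesssim\lambda\phi.
\end{equation}
The second inequality is Schauder's estimate. It applies uniformly because the density $\varpi\simeq v^{-2}$ of $g_P$ satisfies $\Delta_y\log\varpi=2\varpi$, and so has bounded gradient.

In each box, let $\nu:=\sum h(0,w')\delta_{w'}$, the sum being over the plaques of $L$ with $|w'|<2$. By \eqref{h} and (c),
\begin{equation}\label{nu}
\nu(D)\simeq v^2\mu_\lambda(\D\times D)\qquad\text{for }D\subset2\D.
\end{equation}

The first step is local. As in \cite{DW}, the mass close to $p$ is governed by a tail on the edges of the sector. Define
$$I_p(m):=\lambda+\int_{C_p}\min(1,\tau/m)^{\gamma_p-1}d\mu_\lambda\leq2\qquad\text{and}\qquad I:=\sum_{p\in E}I_p.$$

\begin{lemma}\label{local}
For $m\geq4$, we have $m^2\mu_\lambda(B_p\cap\{m\leq v\leq m+1\})\lesssim I_p(m)$. The $\bP$-probability of reaching $B_p\cap\{v\geq m\}$ before time $1/\lambda$ is $\lesssim I_p(m)/(\lambda m)$.
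\end{lemma}

\begin{proof}
Take a smooth concave non-decreasing function $c$ with $c(v)=v$ for $v\leq m-1$ and $c''\leq-1/2$ on $[m,m+1]$. Put $A_1:=c(v)$, $A_2:=m^{1-\gamma_p}H_p$ and
$$\Psi:=\theta_p\,\frac{A_1A_2}{A_1+A_2},$$
with $\Psi:=\theta_pA_1$ on the separatrices. Then $0\leq\Psi\leq v$. By \eqref{H}, we have $A_2\gtrsim m$ and $\Psi\gtrsim m$ on $B_p\cap\{v\geq m\}$.

The quotient is a concave function of $(A_1,A_2)$ and $A_2$ is harmonic. So its Laplacian is at most $A_2^2(A_1+A_2)^{-2}\Delta A_1$. By \eqref{v}, this is non-positive, and at most $-c_1m^2$ when $m\leq v\leq m+1$, for some $c_1>0$. On $C_p$, by \eqref{H}, the quotient and its gradient are $\lesssim\min(1,\tau/m)^{\gamma_p-1}$. Thus $\Delta\Psi\leq f_1-f_2$ with
$$f_1:=c_2\min(1,\tau/m)^{\gamma_p-1}\one_{C_p}\qquad\text{and}\qquad f_2:=c_1m^2\one_{B_p\cap\{m\leq v\leq m+1\}}.$$
The same holds on the separatrices. By It\^o's formula and Fatou's lemma, for every bounded stopping time $t'$,
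$$\bE\Big(e^{-\lambda t'}\Psi(x_{t'})+\int_0^{t'}e^{-\lambda s}f_2(x_s)ds\Big)\leq\bE\,\Psi(x_0)+\frac1\lambda\int f_1d\mu_\lambda\lesssim\frac{I_p(m)}\lambda.$$
Letting $t'\to\infty$ gives the first assertion. For the second one, take for $t'$ the minimum of $1/\lambda$ and the hitting time.
\end{proof}

The second step is global and goes in the opposite direction.

\begin{lemma}\label{global}
Fix a flow box, $1<q<2$, $0<\epsilon<1/2$ and $N>0$. For $s$ large and $m:=s^{1-2\epsilon}$, every disc $D$ of radius $e^{-4s}$ centered in $\D$ satisfies
$$\nu(D)\lesssim m^{-1/q}I(m)+\lambda+s^{-N}.$$
\end{lemma}

\begin{proof}
We smooth $h$ in the transverse direction, show that the result is almost subharmonic on the leaves, and then apply Lemma \ref{iso}.

\smallskip
\noindent\emph{Smoothing.} Let $0\leq\varphi\leq1$ be smooth, supported by $[1,4]$ and equal to $1$ on $[2,3]$. Put $k(t):=\varphi(t/s)^n$ for an integer $n$ with $\epsilon(n-2)\geq2N+2$. Separating the cases $\varphi^2\geq s^{-\epsilon}$ and $\varphi^2<s^{-\epsilon}$, we get
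\begin{equation}\label{k}
s|k'|+s^2|k''|\lesssim\varphi(t/s)^{n-2}\leq s^\epsilon k+s^{-N-1}.
\end{equation}
For $z\in X$, let $\mathcal N_z$ be the tangent complex line $g_0$-orthogonal to the leaf, and $\exp_z$ the exponential map of $g_0$. In a box, let $\varrho(z)\simeq1$ be the length of the vector of $\mathcal N_z$ on which $dw=1$. Define
$$f(z):=\varrho(z)^{2/q}\sum_{\mathbf n\in\mathcal N_z\setminus\{0\},\ \exp_z\mathbf n\in L}|\mathbf n|_0^{-2/q}\,k(-\log|\mathbf n|_0)\,h(\exp_z\mathbf n).$$
Define $f_\flat$ by the same formula, with $\one_{[s,4s]}$ in place of $k$ and $s^{-N-1}h+\lambda\phi$ in place of $h$.

A change of box multiplies $f$ and $f_\flat$ by $|d\widetilde w/dw|^{-2/q}$, which is constant on plaques. Consider an expression homogeneous of degree $q$ in $f$, $f_\flat$ and the leafwise derivatives of $f$. Its product with $dA_0\wedge i\,dw\wedge d\overline w$ is a globally defined measure on $X$. The integrals in this proof are taken in this sense. By a partition of unity, Stokes' formula along the leaves holds for them.

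Let $z=(y,w)$. For $w'$ close to $w$, there is a unique small $\mathbf n\in\mathcal N_z$ with $\exp_z\mathbf n$ in the plaque of $w'$. It is smooth in $(y,w,w')$ and $dw(\mathbf n)=w'-w+O(|w'-w|^2)$. So we can write
$$\exp_z\mathbf n=(y+\delta_1,w')\qquad\text{and}\qquad|\mathbf n|_0=\varrho(z)|w-w'|e^{\delta_2},$$
where $\delta_1,\delta_2$ and their $y$-derivatives of order at most $2$ are $O(|w-w'|)$, uniformly in the boxes. The contribution of this plaque to $f$ is
\begin{equation}\label{term}
|w-w'|^{-2/q}\,e^{-2\delta_2/q}\,k\big(-\log|w-w'|-\log\varrho-\delta_2\big)\,h(y+\delta_1,w').
\end{equation}
It vanishes unless $e^{-4s}\lesssim|w-w'|\lesssim e^{-s}$. By \eqref{h}, the series defining $f$ converges in $C^2$.

The integral of $|w|^{-2}$ over such an annulus is $O(s)$. By Minkowski's inequality, the integral of $f^q$ over a box is therefore $\lesssim s\|\nu\|^q$. By \eqref{nu} and Lemma \ref{local}, we have $\|\nu\|\lesssim1$ for all boxes, and $\|\nu\|\lesssim I(m)$ for those meeting $\{v\geq m\}$. The same argument applies to $f_\flat$, where $\phi$ involves only finitely many plaques in finitely many boxes. Summing over the boxes, we obtain
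\begin{equation}\label{upper}
\int_{m\leq v\leq2m}f^q\lesssim s\,m\,I(m)^q\qquad\text{and}\qquad\int_{v\leq2m}f_\flat^q\lesssim s\,(s^{-Nq}+\lambda^q).
\end{equation}

\smallskip
\noindent\emph{Almost subharmonicity.} On $B_p$, up to a constant on each plaque,
$$\log\varrho=\ell-\log\|z\|-\log\|(\eta z_1,z_2)\|.$$
Hence $|\nabla_y\log\varrho|\lesssim1$ and $|\Delta_y\log\varrho|\lesssim\kappa$ everywhere. By \eqref{h}, the negative part of the $y$-Laplacian of \eqref{term} is at most a constant times
$$|w-w'|^{-2/q}\Big[\lambda\phi+h\big(|k''|+|k'|(\kappa+1/v)+e^{-s}\big)\Big]\one_{[s,4s]}(-\log|\mathbf n|_0).$$
On $\{v\leq2m\}$, both $s^{-2}$ and $s^{-1}(\kappa+1/v)=s^{-1}v\Theta$ are $\lesssim s^{-2\epsilon}\Theta$, and $e^{-s}\lesssim s^{-N-1}\Theta$. Moreover, $\Theta\simeq1$ near the support of $\phi$. Using \eqref{k}, we deduce that
\begin{equation}\label{subh}
-\Delta_0f\lesssim\Theta\,(s^{-\epsilon}f+f_\flat)\qquad\text{on }\{v\leq2m\}.
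\end{equation}

\smallskip
\noindent\emph{Integration by parts.} Let $\theta$ be a cut-off function equal to $1$ for $v\leq m$ and to $0$ for $v\geq2m$, with $|d\theta|_0\lesssim1/m$. Put $u:=\theta f^{q/2}$. As $f$ is non-negative and $C^2$, we have locally $|df|^2=O(f)$. So $u$ and $f^{q-1}df$ are $C^1$. By Lemma \ref{iso},
$$\int\Theta u^2\leq\int u^2\frac{d\vartheta}{dA_0}\leq2\int u\,|du|_0|\vartheta|_0\lesssim\Big(\int\Theta u^2\Big)^{1/2}\Big(\int|du|_0^2\Big)^{1/2}.$$
On the other hand,
$$(q-1)\int\theta^2f^{q-2}|df|_0^2=-\int\theta^2f^{q-1}\Delta_0f-2\int\theta f^{q-1}\langle d\theta,df\rangle_0.$$
Together with \eqref{subh} and the Cauchy--Schwarz inequality, these relations give
$$\int\Theta\theta^2f^q\lesssim\int|du|_0^2\lesssim\int|d\theta|_0^2f^q+\int\Theta\theta^2\big(s^{-\epsilon}f^q+f^{q-1}f_\flat\big).$$
We use $f^{q-1}f_\flat\leq\delta f^q+C_\delta f_\flat^q$ with $\delta$ small. For $s$ large, the terms in $\Theta\theta^2f^q$ are absorbed by the left side. As $\Theta\leq2$, we get from \eqref{upper}
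$$\int\Theta\theta^2f^q\lesssim s\big(m^{-1}I(m)^q+\lambda^q+s^{-Nq}\big).$$

Finally, let $w_0$ be the center of $D$. In the fixed box, \eqref{term} shows that $f\gtrsim\nu(D)|w-w_0|^{-2/q}$ when $Ce^{-3s}\leq|w-w_0|\leq e^{-2s}/C$, for a large constant $C$. So the last integral is $\gtrsim s\,\nu(D)^q$. The lemma follows.
\end{proof}

We now iterate the two lemmas. Let $\gamma_0:=\min_{p\in E}\gamma_p>1$.

\begin{proposition}\label{tail}
Let $0\leq\beta<\gamma_0$, $p\in E$, and let $\mathcal K$ be a compact subset of the punctured chart at $p$. Then
\begin{equation}\label{tailbound}
\mu_\lambda(\mathcal K\cap\{\tau>s\})\lesssim s^{-\beta}+\lambda\qquad\text{for }s>0.
\end{equation}
If moreover $\beta<\gamma_p-1$, then $I_p(m)\lesssim m^{-\beta}+\lambda$.
\end{proposition}

\begin{proof}
The second assertion follows from \eqref{tailbound} with the same $\beta$, because
$$I_p(m)=\lambda+(\gamma_p-1)m^{1-\gamma_p}\int_0^ms^{\gamma_p-2}\mu_\lambda(C_p\cap\{\tau>s\})\,ds.$$
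Call $\beta\geq0$ admissible if \eqref{tailbound} holds for all $p$ and $\mathcal K$. The admissible numbers form an interval containing $0$. Suppose that $\beta<\gamma_0-1$ is admissible. Then $I(m)\lesssim m^{-\beta}+\lambda$, and Lemma \ref{global} gives
$$\nu(D)\lesssim s^{-(1-2\epsilon)(\beta+1/q)}+\lambda$$
for discs of radius $e^{-4s}$. For $s$ large, the set $\mathcal K\cap\{\tau>s\}$ lies within distance $e^{-cs}$ of finitely many plaques of the separatrices, for some $c>0$. Taking $\epsilon$ close to $0$ and $q$ close to $1$, we deduce from \eqref{nu} that every number in $[0,\beta+1)$ is admissible. After finitely many steps, we reach any number smaller than $\gamma_0$.
\end{proof}

The singular points outside $\Lambda$ will be discarded thanks to the following result.

\begin{proposition}\label{attract}
We have $\dist(x_t,\Lambda)\to0$ almost surely for $\bP_x$. In particular, if $p\in E\setminus\Lambda$, then almost surely $x_t\notin B_p$ for $t$ large.
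\end{proposition}

\begin{proof}
Every leaf of $\F|_{\D^2}$ has a separatrix and the point $p$ in its closure. So $\overline B_p\cap\Lambda=\varnothing$ when $p\notin\Lambda$, and the second assertion follows from the first. We can work with $\bP$ and assume that $L\cap\Lambda=\varnothing$.

Fix $0<\beta<\gamma_0-1$ and $\epsilon>0$ with $(1-\epsilon)(1+\beta)>1$. Take $\lambda=1/t$ and $m=t^{1-\epsilon}$. By Lemma \ref{local} and Proposition \ref{tail}, the probability of reaching $\{v\geq m\}$ before time $t$ is $\lesssim tm^{-1-\beta}+1/m$. By Lemma \ref{local} and \eqref{abel}, the expectation of $\int_0^t(v^2\one_{v\leq m})(x_s)ds$ is $\lesssim tm$. The Borel--Cantelli lemma for $t=2^j$ shows that almost surely
$$v(x_t)=O(t^{1-\epsilon})\qquad\text{and}\qquad\int_0^tv(x_s)^2ds=O(t^{2-\epsilon/2}).$$
A continuous local martingale is a time-changed Brownian motion, so it is $o(t)$ when its bracket is $O(t^{2-\epsilon/2})$. Hence, if $u$ is smooth on $L$ and $|du|\lesssim v$, then almost surely
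\begin{equation}\label{drift}
u(x_t)=\int_0^t\Delta u(x_s)ds+o(t).
\end{equation}

The open set $\P^2\setminus\Lambda$ is locally pseudoconvex. Indeed, it is a product in each flow box. Near $p\in E\cap\Lambda$, the set $\Lambda$ contains a separatrix, so $\D^2\setminus\Lambda$ is a locally pseudoconvex open subset of a Stein manifold isomorphic to $\D^*\times\D$, and is Stein. By Takeuchi's theorem \cite{Ta}, the function $u_0:=-\log\dist(\cdot,\Lambda)$, for the Fubini--Study distance, satisfies $dd^cu_0\geq c\,\omega_{\rm FS}$ outside $\Lambda$ with $c>0$. The local flows defining $\F$ preserve $\Lambda$, and are $(1+O(|\zeta|))$-bi-Lipschitz at a small time $\zeta$. So $u_0$ is Lipschitz on $L$ for $g_0$, that is, $|du_0|\lesssim v$.

Let $u_1$ be the convolution of $u_0$, on the universal cover of $L$, with a smooth radial probability kernel of radius $1$. This operation commutes with $\Delta$ and with isometries. So $u_1$ is a smooth subharmonic function on $L$, with $\Delta u_1\gtrsim1$ on $\{v\leq2\}$ and $|u_1-u_0|+|du_1|\lesssim v$. By \eqref{v}, for $\delta>0$ small, $u:=u_1-\delta\log v$ satisfies $\Delta u\gtrsim1$ on $L$. By \eqref{drift}, $u(x_t)$ grows at least linearly. As $v(x_t)=o(t)$, we get $u_0(x_t)\to\infty$.
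\end{proof}

\section{Proof of the main theorems}\label{proof}

We treat both theorems at once. Fix $x\in X$ and work under $\bP_x$. Lift the Brownian motion to the universal cover of the leaf and let $r$ be the distance to the starting point. Let $M,M'$ and $W$ be the It\^o integrals of $\alpha$, $d\psi$ and $dr$. They are continuous local martingales, whose brackets have derivatives $2|\alpha|^2$, $2|d\psi|^2$ and $2$. By Lemma \ref{psi} and the identity $\Delta r=\coth r$, we have
$$S_t+\chi t=M_t-\chi M_t'+\chi\big(\psi(x_t)-\psi(x)\big)\qquad\text{and}\qquad r_t=W_t+\int_0^t\coth r_s\,ds.$$
The second relation gives $r_t\geq t+W_t$, and then $r_t=t+W_t+O(1)$ almost surely.

For Theorem \ref{main}, put $t^*:=t$ and $\iota:=0$. For Theorem \ref{geodesic}, let $t^*$ be the first time at which $r=t$, and put $\iota:=1$. In this case, the lifted point at time $t^*$ is uniformly distributed on the circle of radius $t$. Since $\alpha$ is closed, $S_{t^*}$ has the same law as $S_t^\circ$. In both cases, $t^*/t\to1$ almost surely, $x_{t^*}$ is tight by Lemma \ref{ergodic}, and
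\begin{equation}\label{reduction}
S_{t^*}+\chi t=M_{t^*}-\chi M'_{t^*}+\iota\chi W_{t^*}+(\text{a term bounded in probability}).
\end{equation}

We first identify the constant $K$.

\begin{proposition}\label{positive}
If $p\in E\cap\Lambda$ and $\gamma_p\leq2$, then $\Delta(\theta_pH_p)$ is $\mu$-integrable and its integral $K_p$ is positive.
\end{proposition}

\begin{proof}
Let $\lambda\to0$ in \eqref{tailbound} with $\beta>1$. We see that $\tau$ is locally $\mu$-integrable in the punctured chart. In particular, $\mu$ has no mass on the separatrices. By \eqref{H}, $|\Delta(\theta_pH_p)|\lesssim\tau\one_{C_p}$, which is integrable.

Extend $H_p$ by $0$ outside $\D^2$. It becomes subharmonic on the leaves of the chart, other than the separatrices, and its Laplacian is the measure $\gamma_p|\zeta|^{\gamma_p-1}|d\zeta|$ on $\partial\S$. The function $(1-\theta_p)H_p$ has compact support in the punctured chart. On a plaque, its size, its gradient and the mass of its Laplacian are $O(1+\tau)$. So we can use a partition of unity and integrate by parts on each plaque, against the harmonic weights in (b). The Laplacian of $(1-\theta_p)H_p$ thus has integral $0$ with respect to $T$. This means that $K_p$ is the integral, with respect to $T$, of the above positive measures on $\partial\S$.

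As $p\in\Lambda$, the set $\Lambda$ contains a separatrix, which crosses the boundary of $\D^2$ transversally. The nearby plaques also cross it, and they carry a positive mass of $T$. Hence $K_p>0$.
\end{proof}

When $\gamma\leq2$, we define $K:=\sum c_pK_p>0$ and $V:=J(\gamma)\sum c_p\Delta(\theta_pH_p)$, where both sums are over the $p\in E\cap\Lambda$ with $\gamma_p=\gamma$. So $\int Vd\mu=J(\gamma)K$.

\begin{proposition}\label{stable}
Theorems \ref{main} and \ref{geodesic} hold when $\gamma\leq2$, with this constant $K$. If $\gamma=2$, the variance of $Y$ is $K/2$.
\end{proposition}

\begin{proof}
The brackets of $M'$ and $W$ are $O(t)$, and $\sqrt t=o(a(t))$. By \eqref{reduction} and Doob's inequality, it is enough to study $M_{t^*}/a(t)$. Fix $u>0$ and put $\xi:=u/a(t)$. Then $t\rho_\gamma(\xi)\to c(u)$, where $c(u):=u^\gamma$ if $\gamma<2$ and $c(u):=u^2/2$ if $\gamma=2$. We claim that, in probability,
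\begin{equation}\label{claim}
\int_0^{t^*}V_\xi(x_s)ds\to c(u)\int Vd\mu\qquad\text{and}\qquad\int_0^{t^*}|V_\xi(x_s)|ds\to c(u)\int|V|d\mu.
\end{equation}

Since $|V_\xi|\lesssim\xi$, we can ignore the times $s\leq1$. By Proposition \ref{attract}, we can also ignore the visits to $C_p$ for $p\notin\Lambda$. For $N$ large, the function $V^N:=V\min(1,(N+1-\tau)^+)$ belongs to $C_c(X)$. Note that $\xi^2=o(\rho_\gamma(\xi))$, and $\rho_{\gamma_p}(\xi)=o(\rho_\gamma(\xi))$ if $\gamma_p>\gamma$. So, outside the ignored sets, Lemma \ref{corrector} gives for $N$ fixed and $t\to\infty$
$$\Big|\frac{V_\xi}{\rho_\gamma(\xi)}-V^N\Big|\lesssim o(1)+\sum_{p\in E\cap\Lambda}\min(\tau,1/\xi)\one_{C_p\cap\{\tau>N\}},$$
with an implied constant independent of $N$. Fix $1<\beta<\gamma_0$. By \eqref{abel} and \eqref{tailbound}, the average of the last sum along $(x_s)_{s\leq2t}$ has $\bP$-expectation at most a constant times
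$$N\Big(N^{-\beta}+\frac1t\Big)+\int_N^{1/\xi}\Big(s^{-\beta}+\frac1t\Big)ds\lesssim N^{1-\beta}+\frac1{t\xi}.$$
As $t\xi\to\infty$, this is small when $N$, and then $t$, are large. By absolute continuity, the average over $[1,2t]$ is small in $\bP_x$-probability. We apply Lemma \ref{ergodic} to $V^N$ and $|V^N|$, and let $N\to\infty$. Since $V^N\to V$ in $L^1(\mu)$, we obtain \eqref{claim}.

By It\^o's formula and \eqref{twisted}, the process
$$Z_s:=U_\xi(x_s)\exp\Big(i\xi M_s-\int_0^sV_\xi(x_{s'})ds'\Big)$$
is a local martingale. Let $t'$ be the minimum of $t^*$ and of the time at which the integral of $|V_\xi|$ along the path reaches $1+c(u)\int|V|d\mu$. Up to time $t'$, the process $Z$ is bounded by a constant independent of $t$. Hence $\bE_xZ_{t'}=U_\xi(x)\to1$. By \eqref{claim}, $\bP_x(t'\neq t^*)\to0$. By tightness, $U_\xi(x_{t^*})\to1$ in probability. Using \eqref{claim} again, we conclude that
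$$\bE_x\,e^{iuM_{t^*}/a(t)}\longrightarrow\exp\big(c(u)J(\gamma)K\big).$$
If $\gamma<2$, this is the characteristic function in Theorem \ref{main}. If $\gamma=2$, it is $e^{-Ku^2/4}$. The case $u<0$ follows by conjugation, and L\'evy's continuity theorem gives the result.
\end{proof}

\begin{proposition}\label{gauss}
Theorems \ref{main} and \ref{geodesic} hold when $\gamma>2$. The variance of $Y$ is $\sigma^2:=2\int|\alpha_*|^2d\mu$, and $2\chi^2\leq\sigma^2<\infty$.
\end{proposition}

\begin{proof}
Fix $1<\beta<\min(\gamma_0,\gamma-1)$ and let $p\in E\cap\Lambda$. By Proposition \ref{tail}, we have $I_p(m)\lesssim m^{-\beta}+\lambda$. Letting $\lambda\to0$ in Lemma \ref{local}, we get $\int v^2d\mu<\infty$. Now take $\lambda=1/t$. The $\bP$-probability of reaching $B_p\cap\{v\geq\sqrt t\}$ before time $t$ is $\lesssim t^{(1-\beta)/2}+t^{-1/2}$. Moreover,
$$\int_{B_p\cap\{N<v\leq\sqrt t\}}v^2d\mu_{1/t}\lesssim N^{1-\beta}+t^{-1/2}.$$
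We use \eqref{abel} and absolute continuity for these $p$, and Proposition \ref{attract} for the other singular points. For every $\epsilon>0$, we obtain
\begin{equation}\label{ui}
\lim_{N\to\infty}\limsup_{t\to\infty}\bP_x\Big(\frac1t\int_0^t(v^2\one_{v>N})(x_s)ds>\epsilon\Big)=0.
\end{equation}
So the convergence in Lemma \ref{ergodic} holds for all continuous functions $\varphi=O(v^2)$, in particular for $|\alpha_*|^2$. Therefore, $\langle M-\chi M'\rangle_t/t\to\sigma^2$ in probability.

To take $W$ into account, we show that
\begin{equation}\label{cross}
\frac1t\int_0^t\langle\alpha_*,dr\rangle(x_s)ds\to-\chi\qquad\text{in probability}.
\end{equation}
Let $\omega$ be a smooth bounded $1$-form with bounded divergence on the Poincar\'e disc, and put $g:=\langle\omega,dr\rangle-\Div\omega$. Let $P_s$ be the heat semigroup and $p_s$ the heat kernel with an arbitrary pole $z$. Integrating by parts, we get
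$$P_sg(z)=\int\langle\omega,dr+d\log p_s\rangle\,p_s\,dA$$
and
$$\int|dr+d\log p_s|^2p_s\,dA=1+\mathcal I(s)-2\int\coth r\;p_s\,dA\leq\mathcal I(s)-1.$$
Here $\mathcal I(s):=\int|d\log p_s|^2p_s\,dA$ does not depend on $z$. It is the derivative of the entropy $-\int p_s\log p_s\,dA$, which is equivalent to $s$ as $s\to\infty$, see \cite{Ka}. So $\inf_s\mathcal I(s)\leq1$, and hence $\inf_s\|P_sg\|_\infty=0$. For $s$ fixed, the variables $g(x_{t+s})-P_sg(x_t)$ are bounded, centered, and uncorrelated at times $t$ more than $s$ apart. So the time averages of $g-P_sg$ tend to $0$ in $L^2$, and the same follows for $g$.

Apply this to $\omega:=\varphi(v/N)\alpha_*$, where $\varphi$ is a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By Lemma \ref{psi}, we have $g=\langle\alpha_*,dr\rangle+\chi+O(v\one_{v>N})$. So \eqref{cross} follows from \eqref{ui}.

The bracket of $M-\chi M'+\iota\chi W$ has derivative $2|\alpha_*+\iota\chi\,dr|^2$. By the above, its value at time $t^*$, divided by $t$, tends in probability to $\sigma^2-2\iota\chi^2$. In particular, $\sigma^2\geq2\chi^2$. We write this local martingale as a Brownian motion evaluated at its bracket. Then \eqref{reduction} shows that $(S_{t^*}+\chi t)/\sqrt t$ tends in law to a centered Gaussian variable of variance $\sigma^2-2\iota\chi^2$.

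Finally, since $|\alpha_*+\chi\,dr|^2\geq(|\alpha_*|-\chi)^2$, we have $\sigma^2-2\chi^2\geq2\int(|\alpha_*|-\chi)^2d\mu$. This is positive when $\Lambda$ meets $E$, because $|\alpha_*|$ tends to infinity at $E$.
\end{proof}

Propositions \ref{stable} and \ref{gauss} cover all values of $\gamma$, and their constants do not depend on $x$. Theorems \ref{main} and \ref{geodesic} are proved.

\begin{remark}\rm
The variance in Theorem \ref{geodesic} can vanish only if $\Lambda$ contains no singular point. Then $\F$ would have an exceptional minimal set, and no such example is known on $\P^2$. We do not exclude this case. The limit in Theorem \ref{main} is non-degenerate in all cases.
\end{remark}

\begin{remark}\rm
Apart from the facts (a)--(c), the geometry of $\P^2$ is used twice. Lemma \ref{psi} needs the Chern classes of $N_\F$ and $T_\F$ to be proportional. Proposition \ref{attract}, which is trivial for $x\in\Lambda$, needs Takeuchi's theorem. On a general K\"ahler surface, the fluctuations of the curvature of $N_\F$ along the path would have to be controlled separately.
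\end{remark}

\end{document}
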